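\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage,hyperref}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\let\P\undefined
\newcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\numberwithin{equation}{section}

\title{On the random G equation with arbitrary divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
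We prove homogenization of the G equation, for all but countably many laminar flame speeds, in a class of random flows with arbitrary divergence and mean drift. The flame is quenched below a critical speed; above it, solutions follow an effective equation outside the traps of the flow, and converge uniformly exactly when there are no traps. The proof rests on a sharpness theorem for directed percolation which requires neither symmetry nor positive association.
\end{abstract}
\maketitle

\section{Introduction}
We study the limit $\varepsilon\to0^+$ of the G equation
\begin{equation}\label{eq:G}
\begin{cases}
D_tu^\varepsilon=s|D_xu^\varepsilon|+V(\varepsilon^{-1}x)\cdot D_xu^\varepsilon&\text{in }\R_{>0}\times\R^d,\\
u^\varepsilon(0,\cdot)=u_0&\text{in }\R^d,
\end{cases}
\end{equation}
where $d\ge2$, $s>0$ is the laminar flame speed, $-V$ is a random wind, and $u_0$ is Lipschitz. The number $u^\varepsilon(t,x)$ is the largest value of $u_0$ available at time $t$ to a particle which starts at $x$, drifts with $V(\varepsilon^{-1}\cdot)$, and may add a velocity of size at most $s$. Where $|V|\ge s$ the equation is not coercive. A compressible drift can then form a \emph{trap}, a nonempty bounded set which the particle cannot leave. In a trap, the solution stays near its initial value forever.

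The known homogenization theorems for~\eqref{eq:G} exclude traps by requiring $V$ to be incompressible or nearly so. They give locally uniform convergence to the solution of an effective equation
\begin{equation}\label{eq:eff}
D_t\overline u=\overline H(D_x\overline u)\quad\text{in }\R_{>0}\times\R^d,\qquad \overline u(0,\cdot)=u_0.
\end{equation}
Here we put no condition on the divergence or on the mean of $V$, and we find the limit whether or not there are traps.

We call $V$ an \emph{eddy field} if
\begin{equation}\label{eq:eddy}
V(x)=\sum_{z\in\Z^d}\omega_z(x-z),
\end{equation}
where the $\omega_z\colon\R^d\to\R^d$ are i.i.d., uniformly Lipschitz, and supported in a fixed cube, and their law $\mu$ has star-shaped support in the uniform norm:
\begin{equation}\label{eq:star}
w\in\supp\mu,\quad 0\le a\le1\quad\Longrightarrow\quad aw\in\supp\mu .
\end{equation}
For instance, \eqref{eq:star} holds if eddies of any law are multiplied by independent amplitudes whose law has support $[0,1]$. It also holds for compactly supported moving averages of i.i.d.\ vectors whose law has compact convex support containing $0$.

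Let $\cU_s$ be the set of points which lie in no trap when $\varepsilon=1$, and let $\theta(s):=\E|\cU_s\cap[0,1]^d|$ be its density. The function $\theta$ is nondecreasing and equals $1$ for $s>\|V\|_{L^\infty}$. Set
\[ s_c:=\inf\{s>0\mid\theta(s)>0\},\qquad s_*:=\inf\{s>0\mid\theta(s)=1\}. \]
We can now state the main theorem.

\begin{mainthm}\label{thm:main}
Let $V$ be an eddy field. There are deterministic compact convex sets $\cS_s\ni0$, nondecreasing in $s$, and a countable set $\mathcal N\subseteq(0,\infty)$ with the following properties. Fix $s>0$ and let $\overline u$ solve~\eqref{eq:eff} with $\overline H(p):=\max_{v\in\cS_s}p\cdot v$. Almost surely, for all Lipschitz $u_0$ and all $T>0$:
\begin{enumerate}
\item[(i)] If $s<s_c$, then $\cS_s=\{0\}$, and for all small $\varepsilon$,
\[ |u^\varepsilon(t,x)-u_0(x)|\le C\Lip(u_0)\,\varepsilon\log\varepsilon^{-1}\qquad(t\ge0,\ |x|\le T). \]
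\item[(ii)] If $s>s_c$, then $\cS_s$ has nonempty interior and $(u^\varepsilon-\overline u)_+\to0$ locally uniformly. If also $s\notin\mathcal N$, then
\begin{equation}\label{eq:main}
\int_{|x|\le T}\ \sup_{t\le T}\Big|u^\varepsilon(t,x)-\mathbf 1_{\cU_s}(\varepsilon^{-1}x)\,\overline u(t,x)-\mathbf 1_{\R^d\setminus\cU_s}(\varepsilon^{-1}x)\,u_0(x)\Big|\,dx\longrightarrow0 .
\end{equation}
In particular, $u^\varepsilon\rightharpoonup\theta(s)\overline u+(1-\theta(s))u_0$ weakly in $L^1_{\mathrm{loc}}$.
\item[(iii)] Let $s>s_c$ and $s\notin\mathcal N$. Then $u^\varepsilon\to\overline u$ locally uniformly for all initial data if and only if there are no traps, and this happens if and only if $s>s_*$.
\end{enumerate}
\end{mainthm}

So, above $s_c$, the leading edge of the flame obeys an effective equation, and a fraction $1-\theta(s)$ of the fuel behind it never burns. Bounded traps are the only obstruction to classical homogenization.

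\subsection{How sharp is Theorem~\ref{thm:main}?}
All three regimes occur. Let $W(x):=-(\sin2\pi x_1,\dots,\sin2\pi x_d)$, let $\psi\ge0$ be Lipschitz and compactly supported with $\sum_z\psi(\cdot-z)=1$, and take $\omega_z=a_z\psi W$. Suppose the law of $a_z$ has support $[0,1]$ and gives mass close to one to $[a,2a]$, where $a:=1/(8\sqrt d)$. If $s<a$, a particle can only move a bounded distance without passing near a site with $a_z<a$. These sites are sparse, so $s_c\ge a$. The region $\{|V|\le\frac14\}$ percolates, so $s_c\le\frac14$. For $s<1$, the cube $[-\frac14,\frac14]^d$ is a trap with positive probability. Hence $0<s_c<s_*$.

Assumption~\eqref{eq:star} cannot simply be dropped. The periodic field $V(x)=(\cos2\pi x_2,-\sin4\pi x_2)$ has the form~\eqref{eq:eddy}. For $s<\frac12$, a particle cannot leave the strips $|x_2|\le\frac1{24}$ and $|x_2-\frac12|\le\frac1{24}$. It is swept to the right in the first and to the left in the second, so~\eqref{eq:main} fails for a whole interval of speeds.

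A strong mean wind can put $0$ on the boundary of $\cS_s$. If $V$ and $-V$ have the same law, however, then reversing paths in Proposition~\ref{prop:upper} shows that $\cS_s=-\cS_s$, so $\overline H$ is coercive for every $s>s_c$.

The theorem has three limitations. It gives no rate in (ii) and (iii). We do not know whether $\mathcal N$ can be taken finite. Finally, the proof uses the product structure in~\eqref{eq:eddy}, and does not apply to every field with finite range of dependence.

\subsection{Prior work}
Periodic homogenization of the G equation is due to Xin--Yu~\cite{XY} and Cardaliaguet--Nolen--Souganidis~\cite{CNS}. The latter allow a small divergence, and show by an example with traps that uniform convergence can otherwise fail. Stationary ergodic incompressible flows were treated by Nolen--Novikov~\cite{NN} in the plane and by Cardaliaguet--Souganidis~\cite{CS} in all dimensions. Burago--Ivanov--Novikov~\cite{BIN} and Feldman~\cite{F} bounded waiting times in time-dependent incompressible flows.

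Our starting point is the work of Cooperman~\cite{C}. For mean-zero fields with unit range of dependence whose divergence is small in terms of their Lipschitz norm, he proved uniform convergence at rate $\varepsilon^{1/2}$, up to logarithms. Small divergence makes the flow locally controllable with high probability, so that one can compare it with highly supercritical percolation. To our knowledge, no homogenization theorem was known for steady random flows with traps.

Without small divergence, we must work all the way down to the critical point of a percolation model which is directed and dependent, and has neither symmetry nor the FKG inequality. For Bernoulli percolation, the supercritical phase was analyzed by Grimmett--Marstrand~\cite{GM}; see~\cite{DERST} for transitive graphs. Bezuidenhout--Gray~\cite{BG} and Hartarsky--Szab\'o~\cite{HS} dispense with symmetry in attractive models that have a time direction. Holmes--Salisbury~\cite{HoS} and Beekenkamp~\cite{B} study the directed orthant model. None of these results applies here, but we borrow several ideas.
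\begin{itemize}
\item Seeds, sprinkling and dynamic renormalization come from~\cite{GM}. Adapting the shape of the boxes to an asymmetric model goes back to~\cite{BG,MT}.
\item Our subcritical argument is that of Duminil-Copin--Raoufi--Tassion~\cite{DRT}.
\item Sharp thresholds replace the FKG inequality in~\cite{MRV} and enter the Grimmett--Marstrand argument in~\cite{DKT}. Averaging over translations to make influences small comes from~\cite{BKS}.
\item Trading a continuous parameter for sparse noise appears in~\cite{S}.
\end{itemize}

\subsection{Definitions, assumptions, and conventions}
The Euclidean norm is $|\cdot|$, but all distances and diameters are measured in the $\ell^\infty$ norm. We write $Q_r(x):=x+[-r,r]^d$ and $Q_r:=Q_r(0)$. Points of $\Z^d$ are called \emph{sites}, and $0\in\N$. The eddies are supported in $Q_{\ell_0}$, and $\Lambda\ge1$ bounds the size and Lipschitz constant of every sum~\eqref{eq:eddy} with terms in $\supp\mu$. Constants $c,C>0$ are deterministic and may change from line to line. They never depend on the large integer $n$.

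A Lipschitz curve $\gamma$ is \emph{$s$-admissible} for $V$ if $|\dot\gamma-V(\gamma)|\le s$ almost everywhere. The \emph{reachable set} $\cR^s_t(x)$ consists of the endpoints of such curves of duration $t$ started at $x$. Thus $x\in\cU_s$ if and only if $\bigcup_{t\ge0}\cR^s_t(x)$ is unbounded. For short times, straight lines with velocity within $s/2$ of $V(x)$ are admissible. So the points reachable from $x$, and the points from which $x$ is reachable, both have positive measure. In particular, $\theta(s)=1$ implies that $\cU_s=\R^d$ almost surely.

By the ergodic theorem, a random set which is a $\Z^d$-equivariant function of i.i.d.\ variables has a deterministic density. If the density is positive, then almost surely, for all $R,\rho>0$ and large $n$, the set meets $Q_{\rho n}(x)$ for every $x\in Q_{Rn}$.

\section{Local estimates}
In this section, we show that a small increase in the flame speed is worth a sparse, independent family of windless patches. We then pass to a discrete model.

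\subsection{Calm patches}
By \emph{marks of density $\alpha$} we mean a random set which contains each site independently with probability $\alpha$. The next lemma is the only place where~\eqref{eq:star} is used.

\begin{lem}\label{lem:calm}
Given $\delta,\ell>0$, there are $K,\alpha_0>0$ such that, for every $\alpha\le\alpha_0$, we can couple two copies $V^0,V$ of the eddy field, marks of density $\alpha$ independent of $V^0$, and a Lipschitz function $\chi\colon\R^d\to[0,1]$ so that $|V-\chi V^0|\le\delta$ everywhere. Moreover, $\chi=0$ on $Q_\ell(z)$ for each mark $z$, and $\chi=1$ at distance more than $K$ from the marks.
\end{lem}
\begin{proof}
Let $N\ge2\ell$ be a large integer and let $\delta_1>0$ be small. Fix $\varphi\colon\R^d\to[0,1]$, with Lipschitz constant $1/N$, which vanishes on $Q_N$ and equals $1$ outside $Q_{2N}$.

\emph{Step 1: one block.} Let $\nu$ be the law of $(\omega_z)_{z\in Q_{2N}}$. Its support $\mathcal Y$ is compact and connected in the uniform norm. By~\eqref{eq:star}, the map $\Psi(\omega):=(\varphi(z)\omega_z)_z$ sends $\mathcal Y$ into itself. We claim that, for all small $\beta>0$, there are Markov kernels $P_0,P_1$ on $\mathcal Y$ such that $\beta P_1+(1-\beta)P_0$ preserves $\nu$, the kernel $P_1$ sends $\omega$ to within $\delta_1$ of $\Psi(\omega)$, and $P_0$ sends $\omega$ to within $\delta_1$ of $\omega$.

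Partition $\mathcal Y$ into finitely many Borel cells of positive measure and diameter at most $\delta_1/3$. Call two cells adjacent if their distance is at most $\delta_1/3$. The resulting graph is connected. Let $P_1(\omega,\cdot)$ be $\nu$ conditioned on the cell of $\Psi(\omega)$, and let $\pi,\pi_1$ be the vectors of cell masses of $\nu$ and $\nu P_1$. The vector $\pi_0:=(\pi-\beta\pi_1)/(1-\beta)$ has total mass one and differs from $\pi$ by $O(\beta)$. We can therefore turn $\pi$ into $\pi_0$ by moving masses of size $O(\beta)$ across the edges of a spanning tree. For small $\beta$, no cell gives away more mass than it has. So there is a stochastic matrix, supported on equal or adjacent cells, which takes $\pi$ to $\pi_0$. Let $P_0$ choose a cell according to this matrix and then sample from $\nu$ conditioned on that cell. This proves the claim.

\emph{Step 2: all blocks.} Call $y\in N\Z^d$ active if $y+[-N/2,N/2)^d$ contains a mark. These events are independent, with a common probability $\beta\le N^d\alpha$. Color $y$ by the class of $y/N$ modulo $5$, so that the cubes $Q_{2N}(y)$ of one color are disjoint. Start from the eddies $\omega^0$ of $V^0$ and go through the $5^d$ colors in turn. In each cube of the current color, independently, apply $P_1$ if its center is active and $P_0$ otherwise. The activities of the current color are independent of the current configuration, so each round preserves the law of the eddies. Let $V$ be the resulting field, and set
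\[ \chi:=\prod_{y\text{ active}}\varphi(\cdot-y). \]
Then $\Lip(\chi)\le5^d/N$, and the final eddies satisfy $\|\omega_z-\chi(z)\omega^0_z\|_{L^\infty}\le5^d\delta_1$. Hence $|V-\chi V^0|\le C(\delta_1+1/N)$, which is at most $\delta$ for suitable $\delta_1$ and $N$. The remaining assertions hold with $K:=3N$.
\end{proof}

\subsection{The discrete model}
The percolation arguments will apply to the following class of random graphs.

\begin{defn}
Let $h^{-1}\ge1$ and $\ell\ge2$ be integers, and call the points of $h\Z^d$ \emph{vertices}. A \emph{model} is a directed graph $G$ on the vertices which is a $\Z^d$-equivariant function of i.i.d.\ variables $(X_z)_{z\in\Z^d}$ taking finitely many values. We require that the presence of an edge $(x,y)$ depend only on the $X_z$ with $x,y\in Q_\ell(z)$, and that the edge be absent if there is no such $z$.

The graph $G^\alpha$ is obtained by taking independent marks of density $\alpha$ and adding, for each mark $z$, all edges between vertices of $Q_\ell(z)$.
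\end{defn}

Edges have length at most $2\ell$. Both $G^\alpha$ and the reversal of $G$ are models with the same $\ell$. Also, $(G^\alpha)^{\alpha'}$ can be coupled as a subgraph of $G^{\alpha+\alpha'}$. So, to prove an increasing property of $G^\alpha$ for every $\alpha>0$, we may add independent layers of marks any finite number of times. A cube is \emph{filled} by a layer if all sites within distance $1$ of it are marked in that layer. Any two vertices of a filled cube are joined by a path inside it.

The model sits between two copies of the G equation.

\begin{lem}\label{lem:discrete}
Let $0<s_0<s$. There are a model $G$, which is a function of an eddy field $V^0$, and constants $K,C_0,\alpha_0>0$ with the following property. For each $\alpha\le\alpha_0$, we can couple $V^0$ and $G^\alpha$ with a copy $V$ of $V^0$ so that:
\begin{enumerate}
\item[(a)] If $\gamma\colon[0,n]\to\R^d$ is $s_0$-admissible for $V^0$ and $x_i$ is a vertex nearest to $\gamma(i)$, then $x_0,\dots,x_n$ is a path in $G$. An $s$-admissible curve for $V$ goes from $\gamma(0)$ to $x_1$ in time at most $C_0$.
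\item[(b)] For each edge $(x,y)$ of $G^\alpha$, an $s$-admissible curve for $V$ goes from $x$ to $y$ in time at most $C_0$. It takes time $1$ if no mark is within distance $K$ of $x$.
\item[(c)] The constant curve at any mark is $s$-admissible for $V$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\delta:=\min\{1,(s-s_0)/5\}$. Approximate each $\omega^0_z$ by a function $X_z$ of it with finitely many values in $\supp\mu$, so closely that $\widehat V:=\sum_zX_z(\cdot-z)$ satisfies $|\widehat V-V^0|\le\delta$. Take $h\le\delta/(3\Lambda\sqrt d)$. Put an edge $(x,y)$ in $G$ if an $(s_0+2\delta)$-admissible curve for $\widehat V$ goes from $x$ to $y$ in time $1$. This is a model for any integer $\ell\ge\Lambda+s+\ell_0+2$.

For $\gamma$ as in (a), add to $\gamma$ the piecewise linear interpolation of the offsets $x_i-\gamma(i)$. The result is admissible for $\widehat V$ with speed $s_0+(2+\Lambda)h\sqrt d+\delta\le s_0+2\delta$. So the $x_i$ form a path in $G$. The same bound holds if we replace $x_0$ by $\gamma(0)$.

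Take the coupling of Lemma~\ref{lem:calm}, and let $\gamma$ be any $(s_0+2\delta)$-admissible curve for $\widehat V$. Reparametrize it so that its velocity is multiplied by $\beta:=\max\{\chi(\gamma),\delta/\Lambda\}$. Then
\[ |\beta\dot\gamma-V|\le\beta|\dot\gamma-\widehat V|+(\beta-\chi)|\widehat V|+|\chi\widehat V-V|\le(s_0+2\delta)+\delta+2\delta\le s. \]
The duration is multiplied by at most $\Lambda/\delta$, and is unchanged if $\chi=1$ along $\gamma$. After increasing $K$ by $2\ell$, this proves (a), and (b) for the edges of $G$. Finally, $|V|\le\delta$ on $Q_\ell(z)$ for each mark $z$. There, every curve of speed at most $s-\delta$ is admissible. This gives (c) and the rest of (b).
\end{proof}

We also record a standard Peierls bound.

\begin{lem}\label{lem:peierls}
For all $k\ge1$ and $\kappa>0$ there is $\eta>0$ with the following property. Let $\cB\subseteq\Z^d$ be a random set with range of dependence $k$, which contains each site with probability at most $\eta$. Almost surely, for every $R$ and all large $n$, each sequence of at most $n$ distinct sites which starts in $Q_{Rn}$ and has jumps of length at most $k$ contains at most $\kappa n$ sites of $\cB$.
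\end{lem}
\begin{proof}
There are at most $n(2Rn+1)^d(2k+1)^{dn}2^n$ ways to choose a sequence and a subset of it. A given set of more than $\kappa n$ sites lies in $\cB$ with probability at most $\eta^{\kappa n/(2k+1)^d}$. For small $\eta$, the union bound is summable in $n$.
\end{proof}

\section{Sharp threshold estimates}
Next, we use influence inequalities to measure the effect of adding marks. Let $E$ be an event depending on finitely many i.i.d.\ variables, each with finitely many values. Let $I_z(E)$ be the probability that the variables other than the $z$th fail to determine whether $E$ occurs. We use two known results.

\begin{thm}[Bourgain--Kahn--Kalai--Katznelson--Linial~\cite{BKKKL}; see {\cite[Section 2]{GJN}}]\label{thm:bkkkl}
There is a universal $c_0>0$ such that, if $0<\P[E]<1$, then
\[ \sum_zI_z(E)\ge c_0\,\P[E](1-\P[E])\log\frac1{\max_zI_z(E)}. \]
\end{thm}

\begin{thm}[O'Donnell--Saks--Schramm--Servedio~\cite{OSSS}]\label{thm:osss}
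If a decision tree determines $E$ and reveals the $z$th variable with probability $\delta_z$, then $\P[E](1-\P[E])\le\sum_z\delta_zI_z(E)$.
\end{thm}

Let $G$ be a model, and let $q>0$ be the smallest atom of the law of $X_z$. Let $E$ be an increasing property of directed graphs which depends on finitely many edges. We regard $\{G^t\in E\}$ as a function of the pairs consisting of $X_z$ and the mark at $z$. A mark at $z$ supplies every edge which $X_z$ can affect. So, if the other pairs do not determine the event, then it holds when $z$ is marked, and fails for some value of $X_z$ when $z$ is not marked. Russo's formula gives
\begin{equation}\label{eq:russo}
\frac{d}{dt}\P[G^t\in E]\ge q\sum_zI_z(E)\qquad(0<t<1).
\end{equation}

\subsection{The subcritical case}
Let $\pi_n(t)$ be the probability that $G^t$ has a path from $Q_\ell$ to the complement of $Q_n$, with $\pi_n:=1$ for $n<\ell$. We say that $G$ is \emph{subcritical} if $\pi_n(0)\le Ce^{-cn}$. We say that $G$ \emph{percolates} if, with positive probability, infinitely many vertices are reachable from some vertex. By a union bound over the endpoint of the path, $G$ is subcritical if and only if its reversal is.

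\begin{lem}\label{lem:sub}
If $G$ is not subcritical, then $G^\alpha$ percolates for every $\alpha>0$.
\end{lem}
\begin{proof}
We follow~\cite{DRT}. Suppose that $G^\alpha$ does not percolate, so $\pi_n(\alpha)\to0$. Write $\Sigma_n:=\sum_{k=0}^{n-1}\pi_k$.

For $\ell\le k\le n$, consider the following decision tree for the event defining $\pi_n(t)$. Start from the vertices of the shell $Q_{k+2\ell}\setminus Q_k$. Repeatedly reveal the variables at all $z$ such that $Q_\ell(z)$ meets the current set, and add the vertices of $Q_k$ having an edge into that set. If the final set misses $Q_\ell$, the event fails. Otherwise, which has probability $\pi_k$, reveal everything. The variable at $z$ is revealed with probability at most $\pi_k+\pi_j$, where $j:=|\dist(z,0)-k|-2\ell-1$. The average of this bound over $k$ is at most $C\Sigma_n/n$ when $n\ge2\ell$. By Theorem~\ref{thm:osss} and~\eqref{eq:russo}, there is $n_0$ such that
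\begin{equation}\label{eq:diff}
\pi_n'\ge c\,\frac n{\Sigma_n}\,\pi_n\qquad\text{on }(0,\alpha)\text{ for }n\ge n_0 .
\end{equation}
Since $\pi_i/\Sigma_i\ge\log(\Sigma_{i+1}/\Sigma_i)$, we get $\sum_{i=n_0}^n\pi_i'/i\ge c\log(\Sigma_{n+1}/n_0)$. Integrating over $[\alpha/2,\alpha]$ gives
\[ \log\Sigma_{n+1}(\alpha/2)\le C+C\sum_{i=1}^n\frac{\pi_i(\alpha)}i=o(\log n). \]
Integrating~\eqref{eq:diff} over $[\alpha/4,\alpha/2]$ now gives $\pi_n(\alpha/4)\le Ce^{-c\sqrt n}$, so $\Sigma_n(\alpha/4)$ is bounded. One more integration, over $[0,\alpha/4]$, shows that $G$ is subcritical.
\end{proof}

\subsection{From small to large probability}
The next lemma takes the place of the FKG inequality. For an increasing property $E$, let $E_k$ be the union of the translates of $E$ by the sites of $Q_k$.

\begin{lem}\label{lem:boost}
Let $G$ be a model and let $\alpha>0$. There are $a,k_0>0$ such that, for every $k\ge k_0$ and every increasing $E$ depending on finitely many edges,
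\[ \P[G\in E]\ge k^{-a}\quad\Longrightarrow\quad\P[G^\alpha\in E_k]\ge1-k^{-a}. \]
\end{lem}
\begin{proof}
We may assume $\alpha\le\frac12$. Let $a:=c_0q\alpha/40$ and suppose that the implication fails. Write $f_j(t):=\P[G^t\in E_j]$ and $g_j:=\log(f_j/(1-f_j))$. Then $|g_j(t)|\le a\log k$ for all $j\le k$ and $t\le\alpha$.

Let $m:=\lfloor\sqrt k\rfloor$, and choose $j\in\{0,m,\dots,(m-1)m\}$ and $t\in[\alpha/2,\alpha]$ uniformly at random. The mean of $g_j'(t)$ is at most $4a\alpha^{-1}\log k$, and the mean of $f_{j+m}(t)-f_j(t)$ is at most $1/m$. So we can fix $j$ and $t$ with
\begin{equation}\label{eq:choice}
f_j'(t)\le g_j'(t)\le12a\alpha^{-1}\log k,\qquad f_{j+m}(t)-f_j(t)\le3/m .
\end{equation}
For a site $y\in Q_m$, both $E_j$ and its translate by $y$ lie in $E_{j+m}$. Their symmetric difference therefore has probability at most $6/m$. If the variables other than the $z$th determine one of the two events but not the other, then some value of the $z$th variable produces a configuration in the symmetric difference. Each value has probability at least $q\alpha/2$, so
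\[ |I_z(E_j)-I_{z-y}(E_j)|\le\frac{12}{q\alpha m}. \]
Average over $y$ and use~\eqref{eq:russo} and~\eqref{eq:choice}. For large $k$ we find
\[ \max_zI_z(E_j)\le\frac{12}{q\alpha m}+\frac{f_j'(t)}{qm^d}\le k^{-1/3}. \]
Theorem~\ref{thm:bkkkl} and~\eqref{eq:russo} then give $g_j'(t)\ge\frac13c_0q\log k$, which contradicts~\eqref{eq:choice}.
\end{proof}

\section{Global waiting time estimates}
In this section, we show that if a model is not subcritical, then after marking, any two long paths in a suitable relative position are joined in linear time. The precise statement is Theorem~\ref{thm:link}.

We will repeatedly extend explored sets, as follows. For a finite set $\cA$ of vertices, let $Z(\cA)$ be the set of sites $z$ such that $Q_\ell(z)$ meets $\cA$. Let $\widetilde G$ be obtained from $G$ by resampling $X_z$ for $z\in Z(\cA)$. The two graphs have the same edges out of each vertex at distance more than $2\ell$ from $\cA$.

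Consider a path in $\widetilde G$ which starts within distance $2\ell$ of $\cA$. Its \emph{contact point} $u$ is the vertex following its last vertex within distance $2\ell$ of $\cA$, or its endpoint if there is no such following vertex. From $u$ on, it is a path in $G$. The cube $Q_{4\ell}(u)$, which we call its \emph{bridge}, contains a vertex of $\cA$. A new layer of marks of density $\alpha$ fills the bridge with probability at least
\[ b(\alpha):=\alpha^{(8\ell+3)^d}, \]
and then joins $\cA$ to the end of the path.

Our sets $\cA$ will be the sets of vertices reachable from a given finite set, under restrictions on the location and length of paths. The event that such a set takes a given value $\cA$ depends only on edges out of vertices of $\cA$, and hence only on the $X_z$ with $z\in Z(\cA)$. Conditionally on $\cA$ and these variables, $\widetilde G$ therefore has the law of $G$. Whenever we choose a path or a vertex, we do so by a fixed rule.

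\subsection{Directions of travel}
First, we look for $d$ independent directions in which paths can travel. Without symmetry, clusters may be very elongated, so we allow anisotropic rescalings.

A \emph{frame} is a sequence $A=(A_n)$ of invertible linear maps of $\R^d$ with $\|A_n\|\to0$. In this subsection, $\lim_n$ is the limit along a fixed nonprincipal ultrafilter. Given a model, let $Y_n(A,R)$ be the image under $A_n$ of the set of vertices reachable from $0$ by paths in $A_n^{-1}Q_R$. Let $\Gamma(A)$ be the set of $v\in\R^d$ for which there is an $R$ such that
\[ \lim\nolimits_n\P[Y_n(A,R)\text{ meets }Q_\rho(v)]>0\qquad\text{for all }\rho>0. \]
Limits along an ultrafilter are additive. So, by compactness,
\begin{equation}\label{eq:compact}
F\text{ closed},\quad\lim\nolimits_n\P[Y_n(A,R)\text{ meets }F]>0\quad\Longrightarrow\quad\Gamma(A)\cap F\ne\emptyset .
\end{equation}

\begin{lem}\label{lem:frame}
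Suppose that $G$ is not subcritical and $\alpha>0$. For the model $G^\alpha$, there is a frame $A$ with $e_1,\dots,e_d\in\Gamma(A)$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:sub}, $G^{\alpha/2}$ percolates. With positive probability, it has an infinite path from $Q_1$ and a further layer of marks fills $Q_1$. Almost surely, this layer also fills arbitrarily large cubes along the path. So, with some probability $p_0>0$, the set of vertices reachable from $0$ in $G^\alpha$ contains all vertices of arbitrarily large cubes.

We show by induction on $k\le d$ that, for some frame, $\Gamma$ contains $k$ linearly independent vectors. For $k=0$, take $A_n(x)=x/n$. Suppose that the claim holds for some $k<d$. Composing with a fixed linear map, we may assume that $e_1,\dots,e_k\in\Gamma(A)$, with a common $R\ge1$. Write $Y_n:=Y_n(A,R)$ and $y=(y',y_d)\in\R^{d-1}\times\R$. Fix $\rho>0$ so small that any vectors $v_1',\dots,v_k'\in\R^{d-1}$ within distance $\rho$ of $e_1',\dots,e_k'$, respectively, are linearly independent. Fix $c>0$ such that $2c<p_0$ and $2c<\lim_n\P[Y_n\text{ meets }Q_\rho(e_i)]$ for all $i\le k$.

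Call a linear functional $\phi$ \emph{$n$-confining} if
\[ \P\Big[\max_{Y_n}|\phi|>1\Big]\le c. \]
For each $r$ and all large $n$, with probability more than $c$, the set $A_n^{-1}Y_n$ contains all vertices of some cube $Q_r(z)$ with $z\in\Z^d$. It follows that every $n$-confining $\phi$ satisfies $\|\phi\circ A_n\|\le C/r$. Also, $y\mapsto y_d/R$ is $n$-confining. Thus, for large $n$, the supremum of $\phi(e_d)$ over $n$-confining $\phi$ is positive and finite. Choose an $n$-confining $\phi_n$ which attains more than half of it, and define a new frame by
\[ \widehat A_nx:=\big((A_nx)',\,\phi_n(A_nx)\big). \]

Let $i\le k$. With limiting probability at least $c$, the set $Y_n$ meets $Q_\rho(e_i)$ and $|\phi_n|\le1$ on $Y_n$. On this event, $Y_n(\widehat A,R)$ contains a point $y$ with $y'$ within distance $\rho$ of $e_i'$. By~\eqref{eq:compact}, $\Gamma(\widehat A)$ contains a point $v_i$ with the same property. Since $v_1',\dots,v_k'$ are independent, there is a functional $\lambda(y)=y_d-w\cdot y'$ which vanishes at $v_1,\dots,v_k$.

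The functional $y\mapsto2(\phi_n(y)-w\cdot y')$ takes the value $2\phi_n(e_d)$ at $e_d$, so it is not $n$-confining. Hence, with probability more than $c$, some path in $A_n^{-1}Q_R$ goes from $0$ to a vertex $x$ with $|\lambda(\widehat A_nx)|>\frac12$. Stop it at the first such vertex. Since $\|\widehat A_n\|\to0$, for large $n$ the image of the stopped path under $\widehat A_n$ lies in the bounded set $\{y\mid y'\in[-R,R]^{d-1},\ |\lambda(y)|\le1\}$. By~\eqref{eq:compact}, $\Gamma(\widehat A)$ contains a point with $|\lambda|\ge\frac12$. This point is independent of $v_1,\dots,v_k$, which completes the induction. A final fixed linear map sends the $d$ vectors to $e_1,\dots,e_d$.
\end{proof}

Next, we concatenate these steps and raise their probability. For $x\in\N^d$, write $\Pi_R(x):=\prod_{i=1}^d[-R,x_i+R]$.

\begin{lem}\label{lem:corridor}
Suppose that $G$ is not subcritical and $\alpha>0$. There are a frame $A$ and $R\ge1$ with the following property. For each finite $F\subseteq\N^d$ and each $\eta>0$, there is $r\in\N$ such that, for infinitely many $n$,
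\[ \min_{x\in F}\P\big[G^\alpha\text{ has a path in }A_n^{-1}\Pi_R(x)\text{ from }Q_r\text{ to }A_n^{-1}Q_{1/2}(x)\big]\ge1-\eta . \]
\end{lem}
\begin{proof}
By Lemma~\ref{lem:frame}, after marking we may assume that $e_1,\dots,e_d\in\Gamma(A)$ for $G$ itself, with a common radius $R_0$. We claim that, for all $x\in\N^d$ and $\rho,\beta\in(0,1)$,
\begin{equation}\label{eq:positive}
\lim\nolimits_n\P\big[G^\beta\text{ has a path in }A_n^{-1}\Pi_{R_0+1}(x)\text{ from }0\text{ to }A_n^{-1}Q_\rho(x)\big]>0 .
\end{equation}
This is trivial for $x=0$. Suppose it holds for $x$ and all $\rho,\beta$, and consider $x+e_i$. Let $\cA$ be the set reachable from $0$ in $G^{\beta/2}$ inside $A_n^{-1}\Pi_{R_0+1}(x)$. With positive limiting probability, $\cA$ has a vertex in $A_n^{-1}Q_{\rho/3}(x)$. Let $z$ be a site nearest to that vertex. With conditional probability bounded below along the ultrafilter, the resampled graph has a path in $z+A_n^{-1}Q_{R_0}$ from $z$ to $z+A_n^{-1}Q_{\rho/3}(e_i)$. A new layer of density $\beta/2$ fills its bridge with probability at least $b(\beta/2)$. For large $n$, this produces the path required for $x+e_i$, so~\eqref{eq:positive} follows by induction.

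Now take $\beta=\alpha/2$ and $\rho=\frac14$. Apply Lemma~\ref{lem:boost} to the model $G^{\alpha/2}$, with a further layer of density $\alpha/2$ and with $k=r$. Choose $r$ so that $r^{-a}$ is smaller than $\eta$ and than the limits~\eqref{eq:positive} for $x\in F$. Since $A_nQ_r$ shrinks to $0$, the lemma holds with $R:=R_0+2$.
\end{proof}

\subsection{Percolation estimates}
We need to know that highly supercritical oriented percolation meets every long curve many times. Write points of $\Z^d$ as $(g,y)\in\Z\times\Z^{d-1}$. The \emph{children} of $(g,y)$ are the sites $(g+1,y')$ with $\dist(y,y')\le1$, and an \emph{oriented path} moves from parent to child. The proof uses the decomposition of a sparse set into islands, which goes back to G\'acs; see~\cite{DRS}.

\begin{lem}\label{lem:oriented}
There is $\eta_0=\eta_0(d)>0$ with the following property. Let $\cB\subseteq\Z^d$ be a random set with $\P[S\subseteq\cB]\le\eta_0^{|S|}$ for all finite $S$. Then, with probability at least $\frac34$, the following holds for all large $n$. Every continuous curve in $Q_{n/4}((n,0))$ of diameter at least $n^{1/(2d)}$ passes within distance $1$ of at least $(\log n)^2$ sites which are reached from $0$ by oriented paths avoiding $\cB$.
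\end{lem}
\begin{proof}
\emph{Step 1: islands.} Set $L_0:=1$, $W_k:=1000\cdot2^kL_k$ and $L_{k+1}:=100W_k$. Let $\cB_0:=\cB$ and
\[ \cB_{k+1}:=\{x\in\cB_k\mid L_k<\dist(x,x')\le L_{k+1}/4\text{ for some }x'\in\cB_k\},\qquad\cI_k:=\cB_k\setminus\cB_{k+1}. \]
The set $\cI_k$ splits into \emph{islands} of diameter at most $L_k$ at mutual distances greater than $25W_k$.

By induction, if $x\in\cB_k$, then $\cB$ contains one of $N_k$ deterministic subsets of $Q_{L_k/2}(x)$, each of size $2^k$, where $N_0=1$ and $N_{k+1}\le L_{k+1}^dN_k^2$. Indeed, the subsets for $x$ and $x'$ in the definition of $\cB_{k+1}$ are disjoint. Since $\log L_k=O(k^2)$, we have $N_k\le C^{2^k}$, and so
\begin{equation}\label{eq:rank}
\P[x\in\cB_k]\le(C\eta_0)^{2^k}.
\end{equation}
For small $\eta_0$, it follows that $\cB=\bigcup_k\cI_k$ almost surely. Call a site \emph{clean} if its distance to $\cI_k$ exceeds $W_k$ for every $k$. By~\eqref{eq:rank}, the origin is clean with probability at least $\frac34$ if $\eta_0$ is small.

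\emph{Step 2: if $0$ and $(g,y)$ are clean and $\dist(y,0)\le g/2$, then an oriented path avoiding $\cB$ joins them.} Let $f\colon[0,g]\to\R^{d-1}$ be linear, with $f(0)=0$ and $f(g)=y$. Since $0$ is clean, the graph of $f$ is at distance more than $3L_k$ from $\cI_k$ for all $k$ larger than some $k_1$. We modify $f$ for $k=k_1,\dots,0$ in turn, keeping it $1$-Lipschitz.

At stage $k$, consider each island of $\cI_k$ which is within distance $3L_k$ of a point $(t_0,f(t_0))$ of the graph, and fix one such $t_0$. Add to the first coordinate of $f$ a piecewise linear bump which equals $20L_k$ for $|t-t_0|\le7L_k$ and vanishes for $|t-t_0|\ge W_k/2$. Over the support of the bump, both the old and the new graph are within $W_k$ of the island. So different bumps have disjoint supports, and the clean endpoints do not move. The island lies within $4L_k$ of the old point $(t_0,f(t_0))$, so the new graph is at distance more than $3L_k$ from it, and thus from all of $\cI_k$.

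The bumps at stage $k$ have slope at most $2^{-k}/20$, so $f$ does remain $1$-Lipschitz. The stages after $k$ move it by at most $20\sum_{j<k}L_j\le L_k$. The final graph is therefore at distance more than $2$ from $\cB$. Rounding its coordinates down at integer times gives the path.

\emph{Step 3: a curve of diameter at least $L_k$, which stays at distance more than $W_j+1$ from $\cI_j$ for all $j\ge k$, passes within distance $1$ of at least $2^k$ clean sites.} For $k=0$, take a site nearest to any point of the curve. For the step from $k$ to $k+1$, take a subcurve which joins a point $x$ to the boundary of $Q_{10W_k}(x)$ inside that cube. At most one island of $\cI_k$ is within distance $W_k+1$ of the cube. The distances from $x$ to points in the $(W_k+1)$-neighborhood of this island lie in an interval of length at most $3W_k$. So $[0,10W_k]$ contains two intervals of length $L_k$, at distance at least $3$ from each other, which avoid these values. The curve crosses both of the corresponding shells around $x$. Apply the inductive hypothesis to the two crossings.

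To conclude, let $k$ be minimal with $2^k\ge(\log n)^2$, so that $L_k=n^{o(1)}$. By~\eqref{eq:rank}, for small $\eta_0$, the probability that $\cI_j$ comes within $W_j+1$ of $Q_{2n}$ for some $j\ge k$ is at most $Cn^de^{-(\log n)^2}$. This is summable. Steps 2 and 3 finish the proof.
\end{proof}

We now carry out the renormalization. The argument of~\cite{GM} finds many bridges by closing edges, which we cannot do. Instead, we propagate many well-separated seeds at once. A \emph{chain} is a sequence of vertices with jumps of length at most $2\ell$.

\begin{prop}\label{prop:dense}
Suppose that $G$ is not subcritical and $\alpha>0$. There are a finite set of vertices $\cA_0$, a vector $e\in\R^d$, and $c,C>0$ such that, with probability at least $\frac34$, the following holds for all large $n$. Every chain in $Q_{2cn}(ne)$ of diameter at least $n^{1/d}$ meets at least $c(\log n)^2$ cubes of radius $C$, at mutual distances greater than $2$, each of which contains a vertex reachable from $\cA_0$ in $G^\alpha$ in at most $Cn$ steps.
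\end{prop}
\begin{proof}
After marking, we may assume that the conclusion of Lemma~\ref{lem:corridor} holds for $G$ itself. We use two further layers $\sigma',\sigma''$ of density $\alpha$, one for bridges and one for seeds.

\emph{Step 1: geometry.} Let $\eta_1>0$ be a small constant depending only on $d$. Choose an integer $M$ with $M(1-b(\alpha))^M\le\eta_1/3$, and set
\[ D:=d(R+2),\qquad N:=5DM,\qquad T:=3d^2N . \]
Let $r$ be given by Lemma~\ref{lem:corridor} for $F:=\N^d\cap Q_{5dN}$ and $\eta:=\eta_1/(3M^2)$. Choose $m$ with $M^2(1-\alpha^{(2r+5)^d})^m\le\eta_1/3$. Finally, fix a member of the frame which satisfies the conclusion of that lemma and has very small norm, depending on all these parameters. Call it $A$. The \emph{position} of a point $x$ is $Ax$. Let $\tau(x)$ be the sum of the coordinates of $Ax$.

To each \emph{block} $(g,y)\in\N\times\Z^{d-1}$ we attach the $M$ \emph{slots}
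\[ \Phi(g,y)+5Dj(e_1-e_d)\quad(1\le j\le M),\qquad\text{where }\Phi(g,y):=N\Big(3dg\sum_{i=1}^de_i+\sum_{i=1}^{d-1}y_i(e_i-e_d)\Big). \]
The coordinates of a slot sum to $gT$. The vector from a slot of a block to a slot of one of its children has all coordinates in $[2dN,4dN]$. A \emph{seed} for a slot is a cube $Q_r(z)$, with $z\in\Z^d$, such that $Az$ is within distance $2$ of the slot.

\emph{Step 2: exploration.} Let $\cA_0$ consist of the vertices of one seed for each slot of the block $0$. Let $C_1$ bound the number of vertices with position in any cube of radius $7dN$. Given $\cA_g$, let $\cA_{g+1}$ be the set of vertices reachable from $\cA_g$ in at most $C_1$ steps inside $\{\tau\le(g+1)T+D\}$. The steps may use the edges of $G$, the marks of $\sigma'$ in $\{|\tau-gT|<T/2\}$, and the marks of $\sigma''$ in $\{|\tau-(g+1)T|<T/2\}$.

Thus $\cA_g\subseteq\{\tau\le gT+D\}$, and each vertex of $\cA_g$ is reached from $\cA_0$ in at most $C_1g$ steps. Let $\mathcal F_g$ be generated by $\cA_0,\dots,\cA_g$, the variables $X_z$ for $z\in Z(\cA_g)$, and the marks in the slabs used so far. Given $\mathcal F_g$, the remaining variables and marks are independent and have their original laws.

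Call $(g,y)$ \emph{occupied} if $\cA_g$ contains all vertices of some seed for each of its slots. Let $\cB$ be the set of unoccupied blocks with an occupied parent. Every oriented path from $0$ which avoids $\cB$ consists of occupied blocks.

\emph{Step 3: one generation.} Condition on $\mathcal F_g$, and let $\widetilde G$ be the graph resampled on $Z(\cA_g)$. Consider a block of generation $g+1$ with an occupied parent. Fix such a parent, and seeds $Q_r(z_1),\dots,Q_r(z_M)$ for its slots whose vertices lie in $\cA_g$. For $1\le i,j\le M$, choose $x_{ij}\in F$ such that $Az_i+x_{ij}$ is within $\frac12$ of the $j$th slot of the child. With probability at least $1-M^2\eta$, for every pair $i,j$, the graph $\widetilde G$ has a path $\gamma_{ij}$ in $z_i+A^{-1}\Pi_R(x_{ij})$ from $Q_r(z_i)$ to a position within $1$ of that slot. These paths lie in $\{\tau\le(g+1)T+D\}$.

Let $u_{ij}$ be the contact point of $\gamma_{ij}$, and consider its position relative to the $i$th slot of the parent. Every coordinate is at least $-(R+2)$. The coordinates sum to at most $D+1$, because $u_{ij}$ is within $4\ell$ of $\cA_g$. So the position of $u_{ij}$ is within $2D$ of that slot. Since slots are $5D$ apart, for fixed $j$ the $M$ bridges are far from each other. They lie in the slab where $\sigma'$ is now being used, and are filled independently. With probability at least $1-M(1-b(\alpha))^M$, for every $j$, one of them is filled.

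After $u_{ij}$, the path $\gamma_{ij}$ passes through positions at distances between $1$ and $\frac32$ from the $j$th slot of the child. Since $\|A\|$ is small, we can choose $m$ of its vertices $u$ with such positions, at mutual distances greater than $2r+4$. Each cube $Q_{r+1}(u)$ contains a seed for the slot. With probability at least $1-\eta_1/3$, for every pair $i,j$, one of these cubes is filled by $\sigma''$.

If all of these events occur, then the child is occupied. Indeed, every vertex of the new seeds is reached from $\cA_g$ by a permitted path with positions in a cube of radius $7dN$, and after erasing loops this path has at most $C_1$ steps. The conditional probability that one of the events fails is at most $\eta_1$.

The events depend only on variables of $\widetilde G$ and marks whose positions are within $7dN$ of the image of the child under $\Phi$. So, for blocks of generation $g+1$ at mutual distances greater than $k:=14d$, they are conditionally independent. Since the part of $\cB$ in generations up to $g$ is $\mathcal F_g$-measurable, successive conditioning gives
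\[ \P[S\subseteq\cB]\le\eta_1^{|S|/(2k+1)^d}\le\eta_0^{|S|}\qquad\text{for all finite }S, \]
provided $\eta_1$ was chosen small enough.

\emph{Step 4: conclusion.} Work on the event of Lemma~\ref{lem:oriented}, and let $e:=A^{-1}\Phi(1,0)$. Interpolate a chain as in the statement linearly, and apply the linear map $\Phi^{-1}A$. For small $c$ and large $n$, the result is a curve to which the lemma applies. It passes within distance $1$ of at least $(\log n)^2$ occupied blocks, all of generation at most $2n$. For each such block $(g,y)$, the cube $Q_C(A^{-1}\Phi(g,y))$ contains a vertex of the chain and a vertex of $\cA_g$. A fixed fraction of these cubes are at mutual distances greater than $2$.
\end{proof}

\subsection{A global bound}
We combine a forward and a backward exploration. Given $G$ and $\alpha>0$, write $G':=G^\alpha$ and $G'':=(G')^\alpha$. A vertex $x$ is an \emph{$n$-source} if $G'$ has a path from $x$ to a vertex at distance at least $n^{1/d}$ from $x$. It is an \emph{$n$-sink} if $G'$ has a path to $x$ from such a vertex.

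\begin{thm}\label{thm:link}
Suppose that $G$ is not subcritical and $\alpha>0$. There are $e\in\R^d$ and $c,C>0$ such that, almost surely, the following hold for all $R,\rho>0$ and all large $n$.
\begin{enumerate}
\item[(a)] If $x\in Q_{Rn}$ is an $n$-source and $y\in Q_{cn}(x+ne)$ is an $n$-sink, then $G''$ has a path from $x$ to $y$ with at most $Cn$ steps.
\item[(b)] For every $x\in Q_{Rn}$, the cube $Q_{\rho n}(x)$ contains a mark which is an $n$-sink.
\end{enumerate}
\end{thm}
\begin{proof}
Realize $G'$ as $G^{\alpha/2}$ with an extra layer of marks. Apply Proposition~\ref{prop:dense}, with density $\alpha/2$, to $G$ and to its reversal. This gives sets $\cA_0^\pm$ and vectors $e^\pm$, and both conclusions hold with probability at least $\frac12$. With positive probability, the extra layer also fills a cube containing $0$, $\cA_0^+$ and $\cA_0^-$. Condition on a realization of $G'$ in which all of this happens.

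For each $n$-sink $y\in Q_{cn}(ne^+)$, choose a self-avoiding path of $G'$ in $Q_{n^{1/d}+2\ell}(y)$ which ends at $y$ and has diameter at least $n^{1/d}$. It has at most $Cn$ steps. For large $n$, it meets $c(\log n)^2$ separated cubes of radius $C$, each containing a vertex reachable from $0$ in $Cn$ steps. The last layer of marks fills at least one of these cubes, except with probability $e^{-c(\log n)^2}$. This bound is summable over $y$ and $n$. The same argument applies to sources.

Hence there is $n_0$ such that, with positive probability, the origin is a \emph{hub}, in the following sense. For every $n\ge n_0$, the graph $G''$ has paths of at most $Cn$ steps from $0$ to every $n$-sink in $Q_{cn}(ne^+)$, and from every $n$-source in $Q_{cn}(ne^-)$ to $0$. Define hubs at other sites by translation. By the ergodic theorem, for large $n$ there is a hub $z\in Q_{cn/2}(x-ne^-)$ for every $x\in Q_{Rn}$. If $y\in Q_{cn/2}(x+n(e^+-e^-))$, then $x\in Q_{cn}(z+ne^-)$ and $y\in Q_{cn}(z+ne^+)$. Passing through $z$ proves (a), with $e:=e^+-e^-$.

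By Lemma~\ref{lem:sub}, the reversal of $G^{\alpha/2}$ percolates. If the reversal has an infinite path from $Q_1$ and the extra layer fills $Q_1$, then $0$ is a mark and an $n$-sink for every $n$. This has positive probability, so (b) follows from the ergodic theorem.
\end{proof}

\section{The limit shape}
Next, we identify $\cS_s$. Passage times can be infinite, so we do not use the subadditive ergodic theorem. We define $\cS_s$ through the fastest curves found anywhere in a large cube, and then show that a slightly faster particle can imitate them from a given starting point.

\subsection{The upper bound}
Let $\mathcal D_n:=\{y-x\mid x\in Q_n,\ y\in\cR^s_t(x),\ 0\le t\le n\}$, and define
\[ H_s(p):=\inf\Big\{\lambda\in\R\ \Big|\ \liminf_{n\to\infty}\P\big[\sup p\cdot\mathcal D_n>\lambda n\big]=0\Big\}. \]
This function is positively homogeneous in $p$, nondecreasing in $s$, and lies between $0$ and $(\Lambda+s)|p|$.

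\begin{prop}\label{prop:upper}
The function $H_s$ is the support function of a compact convex set $\cS_s\ni0$, and the following hold.
\begin{enumerate}
\item[(a)] Almost surely, for all $R,\rho>0$ and all large $n$,
\[ \cR^s_t(x)\subseteq x+t\cS_s+Q_{\rho n}\qquad(x\in Q_{Rn},\ 0\le t\le Rn). \]
\item[(b)] Let $v$ be an exposed point of $\cS_s$ and let $\rho>0$. The probability that an $s$-admissible curve goes from $Q_{\rho n}$ to $Q_{\rho n}(nv)$ in time at most $n$ is bounded below for large $n$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix $p$, $\lambda>H_s(p)$, and an integer $k\ge1$. For large $m$, tile $\R^d$ by cells which are translates of $[0,\lfloor m/k\rfloor)^d$ by $\lfloor m/k\rfloor\Z^d$. Call a cell bad if some admissible curve starts in it and increases $p\cdot x$ by more than $\lambda m$ within time $m$. In units of cells, both the range of dependence of the bad set and the distance traveled in time $m$ are at most $Ck$. By the definition of $H_s$, we can choose $m$ so that Lemma~\ref{lem:peierls} applies with $\kappa=1/k$.

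Cut an admissible curve of duration at most $n$ into pieces of duration $m$, and a final shorter piece. Keep the last piece which starts in the same cell as the curve. Then keep the last piece which starts in the cell where the kept piece ends, and continue until the final piece is kept. The kept pieces start in distinct cells, and there are at most $n/m+1$ of them. Each omitted stretch begins and ends in the same cell, so it changes $p\cdot x$ by at most $Cm/k$. If the curve starts in $Q_{Rn}$ and $n$ is large, at most $(n/m+1)/k$ kept pieces start in bad cells, and each of these contributes at most $Cm$. The total increase of $p\cdot x$ is thus at most $(\lambda+C/k)(n+m)$, with $C$ independent of $k$. We conclude that, almost surely, for every $R$,
\begin{equation}\label{eq:upper}
\limsup_{n\to\infty}\frac1n\sup\{p\cdot(y-x)\mid x\in Q_{Rn},\ y\in\cR^s_t(x),\ t\le n\}\le H_s(p).
\end{equation}

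Adding~\eqref{eq:upper} for $p_1$ and $p_2$ shows that $H_s(p_1+p_2)\le H_s(p_1)+H_s(p_2)$. So $H_s$ is the support function of a compact convex set $\cS_s\ni0$. Applying~\eqref{eq:upper} to a countable dense set of $p$, with $\lceil t\rceil$ in place of $n$, proves (a) when $t$ is at least a small multiple of $n$. For smaller $t$, use the speed bound $\Lambda+s$.

For (b), let $p$ expose $v$. There is $\kappa>0$ such that every $w\in\cS_s+Q_\kappa$ with $p\cdot w\ge H_s(p)-\kappa$ lies in $Q_{\rho/2}(v)$. By (a), $\mathcal D_n/n\subseteq\cS_s+Q_\kappa$ with probability tending to one. By the definition of $H_s$, the set $\mathcal D_n/n$ contains a point with $p\cdot w\ge H_s(p)-\kappa$ with probability bounded below. So $\mathcal D_n/n$ meets $Q_{\rho/2}(v)$ with probability bounded below. Cover $Q_n$ by a bounded number of integer translates of $Q_{\rho n/2}$, and use stationarity.
\end{proof}

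\subsection{The lower bound}
Lemma~\ref{lem:boost} makes these fast curves typical, and Theorem~\ref{thm:link} lets us string them together.

\begin{prop}\label{prop:lower}
Let $s_c<s_0<s$. Then $\cS_s$ has nonempty interior. Moreover, for all $R,\rho_0>0$, there is a coupling of two copies $V^0,V$ of the eddy field such that, almost surely, $\cU_{s_0}(V^0)\subseteq\cU_s(V)$ and, for all large $n$,
\begin{equation}\label{eq:lower}
x+t\cS_{s_0}\subseteq\cR^s_t(x)+Q_{\rho_0n}\qquad(x\in\cU_{s_0}(V^0)\cap Q_{Rn},\ 0\le t\le Rn).
\end{equation}
Here the reachable sets are those of $V$.
\end{prop}
\begin{proof}
Take $G$, $K$ and $C_0$ from Lemma~\ref{lem:discrete}. Since $\theta(s_0)>0$, the model $G$ percolates, so it is not subcritical. Let $\rho\in(0,1)$ be small. Choose $\alpha$ so small that Lemma~\ref{lem:discrete} applies to the marks of $G''$, and that Lemma~\ref{lem:peierls} gives the following. Almost surely, for every $R'$ and large $n$,
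\begin{equation}\label{eq:fewmarks}
\begin{gathered}
\text{each self-avoiding chain of at most $2n$ vertices starting in $Q_{R'n}$}\\
\text{has at most $\rho n/C_0$ vertices within distance $K$ of a mark.}
\end{gathered}
\end{equation}
Work in the coupling of Lemma~\ref{lem:discrete}, splitting its marks at random into the two layers of $G''$. Let $e,c,C$ be given by Theorem~\ref{thm:link}.

By Lemma~\ref{lem:discrete}, from each $x\in\cU_{s_0}(V^0)$ we can reach, in time at most $C_0$, a nearby vertex $x_1$ from which $G$ has arbitrarily far-reaching paths. Thus $x\in\cU_s(V)$, and $x_1$ is an $n$-source for every $n$.

\emph{Step 1: the interior.} Fix such an $x_1$, and let $w\in Q_{c/2}$. By Theorem~\ref{thm:link} and Lemma~\ref{lem:discrete}(b), for large $n$ an $s$-admissible curve goes from $x_1$ to a point $n(e+w)+o(n)$ in time at most $C_0Cn$. Proposition~\ref{prop:upper}(a) then gives $e+Q_{c/2}\subseteq C_0C\cS_s$.

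\emph{Step 2: fast segments.} Let $v\ne0$ be an exposed point of $\cS_{s_0}$. We claim that, almost surely, for all $\kappa,R'>0$ and large $n$,
\begin{equation}\label{eq:segments}
\text{for each $x\in Q_{R'n}$, the graph $G'$ has a path of at most $n$ steps from $Q_{\kappa n}(x)$ to $Q_{\kappa n}(x+nv)$.}
\end{equation}
Let $\kappa'>0$. By Proposition~\ref{prop:upper}(b) and Lemma~\ref{lem:discrete}(a), with probability bounded below, $G$ has a path of at most $n$ steps from $Q_{\kappa'n}$ to $Q_{\kappa'n}(nv)$. Apply Lemma~\ref{lem:boost} with $k=\lfloor\kappa'n\rfloor$. With probability at least $1-O(n^{-a})$, the graph $G'$ has such a path from $Q_{2\kappa'n}$ to $Q_{2\kappa'n}(nv)$. The failure probabilities are summable along the sequence $n_j:=\lfloor(1+\kappa')^j\rfloor$, even after a union bound over the boundedly many translates by $\lfloor\kappa'n_j\rfloor\Z^d\cap Q_{3R'n_j}$. For $n_j\le n<n_{j+1}$, one of these paths satisfies~\eqref{eq:segments} with $\kappa$ equal to a fixed multiple of $\kappa'$. This proves the claim.

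\emph{Step 3: concatenation.} A compact convex set is the closed convex hull of its exposed points~\cite[Theorem 18.7]{R}. So $\cS_{s_0}$ has a finite $\rho$-net consisting of points
\[ v=\sum_{i=1}^J\lambda_iv_i,\qquad\lambda_i>0,\quad\sum_{i=1}^J\lambda_i\le1, \]
where the $v_i$ are nonzero exposed points. Fix such a $v$, and let $m:=\lfloor\rho'n\rfloor$, where $\rho'>0$ will be chosen below.

Apply~\eqref{eq:segments} at scale $\lfloor\lambda_in\rfloor$, and trim from each end of the path a portion of diameter about $m^{1/d}$. For large $n$ and every $y\in Q_{R'n}$, this gives a path of at most $\lambda_in$ steps from an $m$-sink in $Q_{cm}(y)$ to an $m$-source in $Q_{cm}(y+\lambda_inv_i)$. Suppose we stand at an $m$-source $x'$, and take $y=x'+me$. By Theorem~\ref{thm:link}(a), we can reach the start of this path in $Cm$ steps. In total, we move to a new $m$-source at $x'+\lambda_inv_i+O(m)$ in at most $\lambda_in+Cm$ steps.

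Start from the vertex $x_1$ associated with $x\in\cU_{s_0}(V^0)\cap Q_{R'n}$, and do this for $i=1,\dots,J$. Then use both parts of Theorem~\ref{thm:link} to move to a mark in $Cm$ more steps. If $\rho'$ is small, we arrive in $Q_{\rho n}(x+nv)$ after at most $(1+\rho)n$ steps of $G''$. Erase loops. By Lemma~\ref{lem:discrete}(b) and~\eqref{eq:fewmarks}, an $s$-admissible curve for $V$ goes from $x$ to this mark in time at most $(1+3\rho)n$. By Lemma~\ref{lem:discrete}(c), it can then rest there. Since the net is finite, we have shown that, almost surely, for every $R'$ and large $n$,
\[ x+n\cS_{s_0}\subseteq\cR^s_t(x)+Q_{2\rho n}\qquad(x\in\cU_{s_0}(V^0)\cap Q_{R'n},\ t\ge(1+3\rho)n). \]
For $\rho n\le t\le Rn$, apply this with $\lfloor t/(1+3\rho)\rfloor$ in place of $n$. For $t\le\rho n$, use the speed bound. We obtain~\eqref{eq:lower} if $\rho$ is small enough in terms of $\rho_0$, $R$ and $\Lambda+s$.
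\end{proof}

\section{Homogenization}
It remains to match the two bounds and return to the equation. Let $\mathcal N$ be the set of $s>0$ such that $s=s_*$, or such that $\theta$ or $s\mapsto\cS_s$ fails to be left-continuous at $s$. The functions $\theta$ and $s\mapsto H_s(p)$, for rational $p$, are monotone. Hence $\mathcal N$ is countable.

\subsection{The reachable set}
We write $\dist_H$ for the Hausdorff distance.

\begin{prop}\label{prop:reach}
\begin{enumerate}
\item[(a)] If $s<s_c$, then the probability that an $s$-admissible curve goes from $Q_1$ to the complement of $Q_n$ is at most $Ce^{-cn}$.
\item[(b)] If $s>s_c$ and $s\notin\mathcal N$, then almost surely, for all $R,\rho>0$, the set
\[ \mathcal E_n:=\Big\{x\in\cU_s\cap Q_{Rn}\ \Big|\ \sup_{0\le t\le Rn}\dist_H(\cR^s_t(x),x+t\cS_s)>\rho n\Big\} \]
has measure $o(n^d)$. If also $s>s_*$, then $\mathcal E_n$ is empty for large $n$.
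\end{enumerate}
\end{prop}
\begin{proof}
For (a), choose $s<s'<s_c$ and apply Lemma~\ref{lem:discrete} to the pair $s,s'$. If $G^{\alpha_0}$ percolated, then with positive probability some vertex would lie in $\cU_{s'}$. So would all points from which it is reachable, and these have positive measure. This contradicts $\theta(s')=0$. By Lemma~\ref{lem:sub}, $G$ is subcritical, and Lemma~\ref{lem:discrete}(a) gives the bound.

For (b), fix $R$ and $\rho$. Take $s_0\in(s_c,s)$ so close to $s$ that $\cS_s\subseteq\cS_{s_0}+Q_{\rho/(2R)}$. Use the coupling of Proposition~\ref{prop:lower} with $\rho_0=\rho/2$. Together with Proposition~\ref{prop:upper}(a), it shows that, for large $n$,
\[ \mathcal E_n\subseteq\big(\cU_s(V)\setminus\cU_{s_0}(V^0)\big)\cap Q_{Rn}. \]
The sets $\cU_{s_0}(V^0)\subseteq\cU_s(V)$ have densities $\theta(s_0)$ and $\theta(s)$, so almost surely
\[ \limsup_{n\to\infty}n^{-d}|\mathcal E_n|\le(2R)^d(\theta(s)-\theta(s_0)). \]
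This statement involves only $V$, so we may let $s_0\uparrow s$. If $s>s_*$, choose $s_0>s_*$. Then $\cU_{s_0}(V^0)=\R^d$, and $\mathcal E_n$ is empty for large $n$.
\end{proof}

\subsection{Solutions of the G equation}
We finish by passing from reachable sets to solutions.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The viscosity solutions of~\eqref{eq:G} and~\eqref{eq:eff} are given by the optimal control formulas (see~\cite{BCD})
\begin{equation}\label{eq:control}
u^\varepsilon(t,x)=\sup_{\varepsilon\cR^s_{t/\varepsilon}(x/\varepsilon)}u_0,\qquad\overline u(t,x)=\sup_{x+t\cS_s}u_0 .
\end{equation}

Let $s<s_c$. By Proposition~\ref{prop:reach}(a) and the Borel--Cantelli lemma, almost surely for large $n$, every admissible curve starting in $Q_n$ stays within distance $C\log n$ of its starting point. Hence $H_s=0$, and~\eqref{eq:control} with $n=\lceil T/\varepsilon\rceil$ gives (i).

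Let $s>s_c$. The set $\cS_s$ has nonempty interior by Proposition~\ref{prop:lower}. Proposition~\ref{prop:upper}(a) and~\eqref{eq:control} show that $(u^\varepsilon-\overline u)_+\to0$ locally uniformly.

Suppose also that $s\notin\mathcal N$. Take $n:=\lceil1/\varepsilon\rceil$ and $R:=T$. If $|x|\le T$ and $x/\varepsilon\in\cU_s\setminus\mathcal E_n$, then
\begin{equation}\label{eq:final}
\sup_{t\le T}|u^\varepsilon(t,x)-\overline u(t,x)|\le C\Lip(u_0)\rho .
\end{equation}
If all admissible curves from $x/\varepsilon$ stay within distance $k$ of it, then $|u^\varepsilon(t,x)-u_0(x)|\le C\Lip(u_0)k\varepsilon$ for all $t$. The density of the points outside $\cU_s$ which lack this property tends to $0$ as $k\to\infty$. The integrand in~\eqref{eq:main} is bounded uniformly in $\varepsilon$. So, using Proposition~\ref{prop:reach}(b) and the ergodic theorem, we obtain~\eqref{eq:main} by letting $\varepsilon\to0$, then $k\to\infty$ and $\rho\to0$. The weak limit follows because $\mathbf 1_{\cU_s}(\varepsilon^{-1}\cdot)\rightharpoonup\theta(s)$. This proves (ii).

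For (iii), note that $s\ne s_*$. If $s>s_*$, then $\cU_s=\R^d$ and $\mathcal E_n$ is eventually empty. There are no traps, and~\eqref{eq:final} gives locally uniform convergence. If $s<s_*$, then $\theta(s)<1$, so traps exist almost surely. Choose $p$ with $\overline H(p)>0$, and let $u_0(x):=p\cdot x$. By (ii), the weak limit of $u^\varepsilon$ is $p\cdot x+\theta(s)t\overline H(p)$. This differs from $\overline u(t,x)=p\cdot x+t\overline H(p)$, so uniform convergence fails.
\end{proof}

\end{document}
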